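\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Hc}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\Sc}{\mathcal S}
\newcommand{\V}{\mathcal V}
\newcommand{\bI}{\mathbf I}
\newcommand{\bJ}{\mathbf J}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\Sing}{\mathrm{Sing}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
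\title{\textbf{Necks, blow-up sets and singularities\\ of triholomorphic maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study bounded-energy sequences of triholomorphic maps from an almost hyper-Hermitian manifold $\M^{4m}$ to a compact hyperK\"ahler manifold. Bellettini and Tian proved that the energy lost in the limit is carried by holomorphic spheres, and that the blow-up set is pseudoholomorphic wherever the limit map is smooth and the set lies in a Lipschitz submanifold. We strengthen both theorems. First, the necks have no length: at almost every blow-up point the bubbles form a connected set attached to the limit map. Second, we remove the Lipschitz hypothesis: where the limit map is smooth, the blow-up set is a smooth submanifold outside a closed set of dimension at most $4m-3$, and each component is pseudoholomorphic for one of finitely many almost complex structures. We also disprove their conjecture that the singular set of the limit has codimension at least three. For every hyperK\"ahler K3 target, we construct examples whose singular set has dimension $4m-2$, on tori with a smooth almost hyper-Hermitian structure arbitrarily close to a flat one.
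\end{abstract}

\section{Introduction}

The triholomorphic map equation is the quaternionic counterpart of the Cauchy--Riemann equation. Proposals to count its solutions, in gauge theory and in hyperK\"ahler Floer theory, require a description of the ways in which solutions degenerate.

Let $(\M,g)$ be a compact \textit{almost hyper-Hermitian} manifold of dimension $d=4m$. It thus has smooth orthogonal almost complex structures $i_1,i_2,i_3$ with $i_1i_2=i_3$. Let $(\N,h,I_1,I_2,I_3)$ be a compact hyperK\"ahler manifold, isometrically embedded in $\R^Q$. A map $u\in W^{1,2}(\M,\N)$ is \textit{triholomorphic} if
\begin{equation}\label{eq:tri}
du=\sum_{a=1}^3 I_a\,du\,i_a \qquad\text{a.e.}
\end{equation}
We call it \textit{admissible} if moreover, in the sense of distributions,
\begin{equation}\label{eq:closed}
d(u^*\alpha)=0\qquad\text{for all closed $2$-forms $\alpha$ on $\N$.}
\end{equation}
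This is the class studied by Bellettini and Tian \cite{BT}. We write $\Sing_u$ for the complement of the largest open set on which $u$ is smooth, and $E(u)=\int|du|^2$. For $\xi\in\R^3$ put $i_\xi=\sum\xi_ai_a$, $I_\xi=\sum\xi_aI_a$ and $\Omega_\xi=h(\cdot,I_\xi\cdot)$. If $|\xi|=1$, then $\Omega_\xi$ is the K\"ahler form of $-I_\xi$, and $(i_\xi,-I_\xi)$-holomorphic maps solve \eqref{eq:tri}. We regard $H_2(\N,\Z)$ modulo torsion, and for a class $A$ we set
\[
\Omega(A)=(\Omega_1(A),\Omega_2(A),\Omega_3(A)),\qquad \xi_A=\Omega(A)/|\Omega(A)|\quad\text{if }\Omega(A)\ne0 .
\]

Let $u_\ell$ be admissible maps with bounded energy. By \cite{BT}, which builds on Lin's theory \cite{Lin}, a subsequence converges weakly to a map $u$. The convergence is smooth outside a closed $(d-2)$-rectifiable \textit{blow-up set} $\Sigma$, and
\begin{equation}\label{eq:defect}
|du_\ell|^2\,d\Hc^d\rightharpoonup|du|^2\,d\Hc^d+\nu,\qquad \nu=\Theta\,\Hc^{d-2}\res\Sigma,\qquad \Sigma=\Sing_u\cup\spt\nu .
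\end{equation}
The quantization theorem \cite[Theorem 1.2]{BT} identifies $\Theta(x)$, for a.e.\ $x$, with the total energy of finitely many bubbles. Wang \cite{Wang} had proved this for hyperK\"ahler $\M$. For stationary harmonic maps it is due to Lin and Rivi\`ere \cite{LR} for spherical targets and to Naber and Valtorta \cite{NV} in general.

An energy identity does not locate the bubbles, since a long neck can cover a definite distance in $\N$ with almost no energy. Our first result excludes this. A \textit{bubble at $x$} means a non-constant map $S^2=\R^2\cup\{\infty\}\to\N$ that is the limit, locally uniformly off a finite set, of maps $w\mapsto u_{\ell_k}(\exp_x(y_k+s_kw))$, where $w\in(T_x\Sigma)^\perp$, $y_k\to0$ and $s_k\to0$.

\begin{thm}\label{thm:neck}
After passing to a subsequence, there are a finite set $\A\subset H_2(\N,\Z)$, with $\Omega(\A)$ contained in an open half-space $\{e\cdot\xi>0\}$ of $\R^3$, and a measurable map $A:\Sigma\to\A$, such that the following hold for $\Hc^{d-2}$-a.e.\ $x\in\Sigma$, with $\xi=\xi_{A(x)}$.
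\begin{description}
\item[(i)] $T_x\Sigma$ is $i_\xi$-invariant and $\Theta(x)=2|\Omega(A(x))|$.
\item[(ii)] There are $(-I_\xi)$-holomorphic bubbles $\phi_1,\dots,\phi_S$ at $x$ with $A(x)=\sum_s[\phi_s]$, and hence $\Theta(x)=\sum_sE(\phi_s)$.
\item[(iii)] The set $\bigcup_s\phi_s(S^2)$ is connected. It contains $u(x)$ if $x$ is a Lebesgue point of $u$, in particular if $x\notin\Sing_u$.
\end{description}
\end{thm}

On two-dimensional domains statements like (iii) are classical \cite{PW,Parker}. For Fueter maps on three-manifolds, (iii) was recently proposed by Rzemieniecki \cite{Rz}, whose theorem on the non-genericity of bubbling takes the attachment of the bubbles as a hypothesis. Section \ref{sec:Fueter} shows that this hypothesis always holds. The new ingredient is that the mixed second derivatives, taken once along $\Sigma$, tend to zero in $L^1$ after rescaling.

\medskip

The second compactness theorem of Bellettini and Tian \cite[Theorem 1.3]{BT} shows that $\Sigma$ is smooth and pseudoholomorphic in a ball disjoint from $\Sing_u$, provided that in this ball $\Sigma$ lies in a connected Lipschitz submanifold. We need no such hypothesis. Let $\Xi=\{\xi_A:A\in\A\}$, a finite set. For $\xi\in\Xi$ put
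\[
\nu_\xi=\nu\res\{x:\xi_{A(x)}=\xi\},\qquad\Gamma_\xi=\spt\nu_\xi,
\]
so that $\Sigma=\Sing_u\cup\bigcup_\xi\Gamma_\xi$. An \textit{$i_\xi$-variety} in an open set is the support of an integral $(d-2)$-cycle there whose tangent planes are $i_\xi$-invariant and have the complex orientation.

\begin{thm}\label{thm:structure}
Let $O\subset\M$ be an open set on which $u$ satisfies \eqref{eq:closed}, for instance $O=\M\setminus\Sing_u$. Let $Z$ be the relatively closed set of points of $O$ that lie in at least two of the $\Gamma_\xi$.
\begin{description}
\item[(i)] $Z$ has Hausdorff dimension at most $4m-3$.
\item[(ii)] In $O\setminus Z$ each $\Gamma_\xi$ is an $i_\xi$-variety. It is a smooth $i_\xi$-pseudoholomorphic submanifold outside a relatively closed set of dimension at most $4m-4$, which is discrete in $O\setminus Z$ if $m=1$. On this submanifold $A$ and $\Theta$ are locally constant.
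\item[(iii)] For every $x\in\Gamma_\xi\setminus\Sing_u$, the point $u(x)$ lies on a non-constant $(-I_\xi)$-holomorphic sphere.
\item[(iv)] If $x\in Z$ and the vectors $\xi$ with $x\in\Gamma_\xi$ are linearly independent, then each $\Gamma_\xi$ is an $i_\xi$-variety in a full neighbourhood of $x$.
\end{description}
\end{thm}

In the Lipschitz case, the constancy theorem applied to the cycles $T_\alpha$ of Section \ref{sec:blowup} shows that $A$ is constant on the submanifold. Then $Z$ is empty in the ball, and we are back in the situation of \cite{BT}.

\medskip

Bellettini and Tian conjectured that $\Sing_u$ has codimension at least three and that $\Sigma$ consists of finitely many pseudoholomorphic varieties with no boundary outside $\Sing_u$ \cite[Section 1]{BT}. By (iii) and (iv), this description of $\Sigma$ is valid near any $x\notin\Sing_u$, unless $u(x)$ lies on rational curves for at least three pairwise non-proportional structures $I_\xi$. The assertion on $\Sing_u$, however, is false.

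\begin{thm}\label{thm:example}
Let $\N$ be a K3 surface with any hyperK\"ahler structure, and let $K$ be a non-empty compact nowhere dense subset of the open unit disc in $\C$. There are a flat hyperK\"ahler torus $\M=(\C/\Lambda)^2$, with the unit disc embedded in $\C/\Lambda$, and points $x_1,x_2\in\M$ with the following property. Every $C^\infty$-neighbourhood of the flat structure contains a smooth almost hyper-Hermitian structure that admits a triholomorphic map $u\in W^{1,2}(\M,\N)$ with
\[
\Sing_u=(\{0\}\times K)\cup\{x_1,x_2\}.
\]
Moreover:
\begin{description}
\item[(i)] If $K$ has zero area, then $u$ is admissible.
\item[(ii)] For any $K$, the map $u$ is a weak limit of maps $u_\eps$ that are smooth off $\{x_1,x_2\}$ and admissible for structures converging in $C^\infty$ to that of $u$. The defect measure is a positive multiple of $\Hc^2\res(\{0\}\times K)$.
\end{description}
\end{thm}

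Take $K$ of zero area and dimension two, and multiply $\M$ by a flat torus of dimension $4m-4$. For every $m$ we obtain an admissible map with $\dim\Sing_u=4m-2$. The constant sequence $u_\ell=u$ contradicts the conjecture. This also answers negatively the question in \cite{BT} of whether admissible maps are smooth off a set of codimension four, and shows that the exponent in their estimate $\Hc^{4m-2}(\Sing_u)=0$ is optimal. By contrast, codimension four does hold for pseudoholomorphic maps into projective varieties that satisfy \eqref{eq:closed}, by Rivi\`ere--Tian \cite{RT} and Caniato \cite{Can}.

\begin{rem}
The closest precedent for Theorem \ref{thm:example} is the work of Jiang, Li and Yu \cite{JLY}, who disproved the codimension three conjecture for stationary harmonic maps; see also Simon \cite{Simon2} for minimal hypersurfaces. As in \cite{JLY}, we let the scale of a bubble vanish to infinite order on the prescribed set, and we absorb an error into the geometric data. They use an equivariant ansatz and alter the metric of the target. Our target is fixed and has no continuous symmetry, so we solve the equation to all orders and alter the domain.
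\end{rem}

\begin{rem}
Recording concentration by a current with coefficients in $H_2(\N,\Z)$ is an idea from the theory of Cartesian currents \cite{GMS}. The homological and calibration viewpoint on $\Sigma$ is that of \cite{BT}. Walpuski \cite{Wal} proved the finiteness of $\Xi$ for Fueter sections with simple fibres and $b_2\ge6$. Y.~Li \cite{Li} has related results on one-dimensional cycles arising in adiabatic limits. The bound announced in \cite{OA} for the singular set of stationary integral varifolds does not apply to $\nu$, which need not be stationary and can have incommensurable multiplicities.
\end{rem}

\begin{rem}
The bound in Theorem \ref{thm:structure}(i) is attained. On $\mathbb H/\Z^4$, compose the $i_1$-holomorphic projection to a $2$-torus with $\wp/\ell$ and with a rational curve in a K3 surface. Do the same for $i_2$, with a second K3 surface. The product maps concentrate on two tori that meet along a circle.

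Two questions are not settled here. We do not know whether a $\Gamma_\xi$ can really have boundary along $Z$. Nor do we know whether $\dim\Sing_u\le4m-3$ when $\M$ is hyperK\"ahler or real analytic.
\end{rem}

\section{Dirichlet energy and blow up analysis}\label{sec:blowup}

We use the following facts from \cite[Sections 2, 3.3 and 4]{BT}.
\begin{description}
\item[(F1)] There are $\eps_0,r_0>0$ such that, if $r<r_0$ and $r^{2-d}\int_{B_r(x)}|du_\ell|^2<\eps_0$, then $u_\ell$ is smooth on $B_{r/2}(x)$ and $|du_\ell|\le C/r$ there. Also $\Hc^{d-2}(\Sing_{u_\ell})=0$.
\item[(F2)] $\Sigma$ is closed and rectifiable with finite $\Hc^{d-2}$-measure, and $u_\ell\to u$ in $C^1_{\rm loc}(\M\setminus\Sigma)$. The energy measures converge as in \eqref{eq:defect}, with $C^{-1}\le\Theta\le C$ a.e.
\end{description}
Pairing \eqref{eq:tri} with $du(X)$ gives the pointwise identity
\begin{equation}\label{eq:pull}
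(u_\ell^*h)(X,Y)=\sum_a(u_\ell^*\Omega_a)(X,i_aY).
\end{equation}
All the $i_\xi$, $|\xi|=1$, define the same orientation of $\M$, which we use.

\begin{prop}\label{prop:class}
Along a subsequence there are $\A$ and $A:\Sigma\to\A$ as in Theorem \ref{thm:neck}, satisfying part (i) of that theorem, such that
\begin{equation}\label{eq:T}
\lim_{\ell\to\infty}\int(u_\ell^*\alpha-u^*\alpha)\wedge\psi=T_\alpha(\psi):=\int_\Sigma\alpha(A(x))\,\psi(\vec\Sigma(x))\,d\Hc^{d-2}
\end{equation}
for all closed $2$-forms $\alpha$ on $\N$ and all smooth $(d-2)$-forms $\psi$ on $\M$. Here $\vec\Sigma(x)$ is $T_x\Sigma$ oriented by $i_{\xi_{A(x)}}$.
\end{prop}

\begin{proof}
If $\alpha=d\beta$, then $u_\ell^*\alpha=d(u_\ell^*\beta)\to u^*\alpha$ as distributions. Since $H^2(\N,\R)$ is finite dimensional, (F2) gives a subsequence along which, as tensor-valued measures,
\[
u_\ell^*h\rightharpoonup u^*h+q\,\Hc^{d-2}\res\Sigma,\qquad
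u_\ell^*\alpha\rightharpoonup u^*\alpha+\sigma_\alpha\,\Hc^{d-2}\res\Sigma
\]
for every closed $\alpha$. The tensor $q$ is symmetric and non-negative with trace $\Theta$. The $2$-form $\sigma_\alpha$ depends linearly on $[\alpha]$, and $|\sigma_\alpha|\le C\|\alpha\|_\infty$. By \eqref{eq:pull},
\begin{equation}\label{eq:q}
q(X,Y)=\sum_a\sigma_{\Omega_a}(X,i_aY).
\end{equation}

\textbf{Rescaling.} At a.e.\ $x\in\Sigma$ the approximate tangent plane $P$ exists, $x$ is a Lebesgue point of $q$ and $\sigma$ for $\Hc^{d-2}\res\Sigma$, and $r^{2-d}\int_{B_r(x)}|du|^2\to0$. Fix such a point, and take normal coordinates $y=(w,z)\in\R^2\times\R^{d-2}$ with $P=\{w=0\}$. A diagonal argument gives $r_k\to0$ and $\ell_k\to\infty$ such that $v_k(y)=u_{\ell_k}(\exp_x(r_ky))$ converges in $L^2_{\rm loc}$ to a constant $p\in\N$, and
\begin{equation}\label{eq:vk}
v_k^*h\rightharpoonup q(x)\,\Hc^{d-2}\res P,\qquad v_k^*\alpha\rightharpoonup\sigma_\alpha(x)\,\Hc^{d-2}\res P .
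\end{equation}
We have $p=u(x)$ if $x$ is a Lebesgue point of $u$. The rescaled structures converge smoothly to the constant structure of $T_x\M$. By (F1), on compact subsets of $\R^d\setminus P$ the $v_k$ are eventually smooth, have bounded gradients and converge uniformly to $p$.

The second limit in \eqref{eq:vk} is closed. This forces $dw_j\wedge\sigma_\alpha(x)=0$ for $j=1,2$. Hence there is $A\in H_2(\N,\R)$ with $\sigma_\alpha(x)=\alpha(A)\,dw_1\wedge dw_2$ for all $\alpha$.

\textbf{Integrality.} On $\{|z|<1\}$ define $\tilde v_k$ to be $v_k$ for $|w|\le1$ and $p$ for $|w|\ge2$, interpolating with a cut-off in a chart around $p$. The form $\tilde v_k^*\alpha$ is closed and vanishes for $|w|\ge2$. Its integral over $\R^2\times\{z\}$ therefore has zero distributional gradient in $z$. For a.e.\ $z$ the slice misses $\Sing_{v_k}$ and defines a smooth sphere in $\N$. Thus almost all slices represent one integral class $A_k$. Integrating in $z$ and using \eqref{eq:vk}, we find $\alpha(A_k)\to\alpha(A)$. So $A$ is integral, and $A_k=A$ for large $k$. Since $|\alpha(A)|\le C\|\alpha\|_\infty$, only finitely many classes occur as $x$ varies.

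\textbf{Holomorphicity.} Identity \eqref{eq:q} becomes $q(X,Y)=(dw_1\wedge dw_2)(X,i_{\Omega(A)}Y)$. As $q\neq0$, we have $\Omega(A)\ne0$; put $\xi=\xi_A$. The formula shows that $q(X,\cdot)=0$ for $X\in P$. By symmetry $q(\cdot,Y)=0$ for $Y\in P$, which says that $i_\xi P=P$. Then $i_\xi\p_{w_1}=\pm\p_{w_2}$, and the sign is $+$ because $q\ge0$. Taking the trace gives $\Theta=2|\Omega(A)|$.

Exchanging $w_1$ and $w_2$ replaces $A$ by $-A$. Choose $e\in\R^3$ orthogonal to none of the vectors $\Omega(A)$ that occur, and fix the sign by $e\cdot\Omega(A)>0$. Then $A(x)$ is determined by $\sigma(x)$, so it is measurable, and \eqref{eq:T} holds.
\end{proof}

We record two further properties of $v_k$. Since $q$ vanishes on $P$, and the energy is bounded and concentrates on $P$,
\begin{equation}\label{eq:slow}
\nabla_zv_k\to0\ \text{ in }L^2_{\rm loc},\qquad \nabla v_k\to0\ \text{ in }L^{3/2}_{\rm loc}.
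\end{equation}
Also, for a.e.\ $z$ with $|z|<1$ and every disc $D_\rho=\{|w|<\rho\}$ with $\rho\le1$,
\begin{equation}\label{eq:sliceclass}
\int_{D_\rho}v_k(\cdot,z)^*\alpha\longrightarrow\alpha(A).
\end{equation}
Indeed, the integral of $\tilde v_k(\cdot,z)^*\alpha$ over $|w|\ge\rho$ tends to zero, by Stokes' theorem for a local primitive of $\alpha$ that vanishes at $p$.

\section{Analysis of the PDE}\label{sec:PDE}

We keep the point $x$ and the maps $v_k$ of the previous section. Indices $1,2$ refer to $w$, and $3,\dots,d$ to $z$. We write $\{f_1,f_2\}_{js}=\p_jf_1\,\p_sf_2-\p_sf_1\,\p_jf_2$.

\subsection{Jacobians with a slow variable}

Let $\mathfrak H^1$ be the Hardy space of $\R^d$. By Coifman--Lions--Meyer--Semmes \cite{CLMS},
\[
\|\{f_1,f_2\}_{js}\|_{\mathfrak H^1}\le C\|\nabla f_1\|_2\|\nabla f_2\|_2 .
\]
We need a version that detects the smallness of the $z$-derivatives.

\begin{lem}\label{lem:jac}
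Let $f_1,f_2\in W^{1,2}(\R^d)$ satisfy $\|\nabla f_i\|_2\le1$ and $\|\nabla_zf_i\|_2\le\eps\le1$. If $j<s$ and $s\ge3$, then $\|\{f_1,f_2\}_{js}\|_{\mathfrak H^1}\le C\sqrt\eps$.
\end{lem}

\begin{proof}
Put $\tilde f_i(w,z)=f_i(w,z/\eps)$ and $(\Phi f)(w,z)=\eps^{d-2}f(w,\eps z)$. Then $\|\nabla\tilde f_i\|_2^2\le2\eps^{d-2}$, and
\[
\{f_1,f_2\}_{js}=\eps^{t}\,\eps^{2-d}\,\Phi\{\tilde f_1,\tilde f_2\}_{js}\quad\text{with }t\in\{1,2\}.
\]
So it suffices to show that $\Phi$ has norm at most $C\eps^{-1/2}$ on $\mathfrak H^1$. We use the atomic decomposition \cite[Chapter III]{Stein}. Let $f$ be an $L^\infty$-atom on a ball of radius $r$. Then $\Phi f$ has mean zero and is supported in a ball $B$ of radius $r/\eps$. It satisfies $\|\Phi f\|_1\le1$ and $\|\Phi f\|_\infty\le\eps^{-2}|B|^{-1}$. Hence $\|\Phi f\|_{4/3}\le\eps^{-1/2}|B|^{-1/4}$, so that $\sqrt\eps\,\Phi f$ is an $L^{4/3}$-atom. Such atoms are bounded in $\mathfrak H^1$.
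\end{proof}

\subsection{Mixed second derivatives}

Let $\mathfrak h^1$ be the local Hardy space and $X^s=(1-\Delta)^{-s/2}\mathfrak h^1=F^s_{1,2}(\R^d)$. We use these standard facts \cite{Gold,Triebel}. There are continuous inclusions $\mathfrak H^1\subset X^0\subset L^1$ and $X^s\subset X^{s-1}$. The $L^{3/2}$ functions supported in a fixed ball embed continuously in $X^0$. Derivatives map $X^s$ to $X^{s-1}$. Multiplication by a smooth function is bounded on $X^s$, with norm controlled by the suprema of finitely many of its derivatives.

Fix $\psi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$, and put $V_k=\psi\,(v_k-p)$.

\begin{prop}\label{prop:mixed}
$V_k$ is bounded in $W^{2,1}(\R^d)$, and $\nabla_zV_k\to0$ in $W^{1,1}(\R^d)$.
\end{prop}

\begin{proof}
We start from the Jacobian structure found in \cite[Section 3.1]{BT}. Regard $I_a$ as a smooth $Q\times Q$ matrix function on $\N$. In terms of the rescaled structures, \eqref{eq:tri} reads
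\[
g_k^{jl}\p_lv_k=B_k^{js}\p_sv_k,\qquad B_k^{js}=\sum_ag_k^{jl}(i_{a,k})_l^s\,I_a(v_k)=-B_k^{sj},
\]
with summation over repeated indices. Therefore $\p_j(g_k^{jl}\p_lv_k)=\sum_{j<s}\{B_k^{js},v_k\}_{js}$.

The $B_k$ converge in $L^2_{\rm loc}$ to a constant $B_\infty$. Let $\tilde B_k$ be $B_k-B_\infty$ times a fixed cut-off equal to $1$ on $B_3$. By \eqref{eq:slow}, the gradients of $\tilde B_k$ and $V_k$ are bounded in $L^2$, and their $z$-derivatives tend to zero in $L^2$. Modify $g_k$ outside $B_3$ so that $g_k^{jl}-\delta^{jl}\to0$ in $C_c^\infty(B_4)$, and set $L_k=1-\p_jg_k^{jl}\p_l$. Then
\[
L_kV_k=F_k:=-\sum_{j<s}\{\tilde B_k^{js},V_k\}_{js}+R_k,
\]
where $R_k$ is supported in $B_3$ and $|R_k|\le C(|v_k-p|+|\nabla v_k|)$. By \eqref{eq:slow}, $R_k\to0$ in $X^0$. In particular $F_k$ is bounded in $X^0$.

For large $k$, $L_k$ is a small perturbation of $1-\Delta$. It is thus an isomorphism $X^2\to X^0$, $X^1\to X^{-1}$ and $H^{-d}\to H^{-d-2}$, with uniformly bounded inverses. Both $V_k$ and $X^2$ lie in the Sobolev space $H^{-d}$, so $V_k$ is the solution in $X^2$. Hence $V_k$ is bounded in $X^2\subset W^{2,1}$.

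By Lemma \ref{lem:jac}, every Jacobian in $F_k$ tends to zero in $X^0$, except possibly the one with $(j,s)=(1,2)$. For that term we use $d(df_1\wedge df_2)=0$, that is,
\[
\p_s\{f_1,f_2\}_{12}=\p_2\{f_1,f_2\}_{1s}-\p_1\{f_1,f_2\}_{2s}\qquad(s\ge3).
\]
Lemma \ref{lem:jac} applies to both Jacobians on the right. Thus $\p_sF_k\to0$ in $X^{-1}$ for $s\ge3$, and
\[
L_k\p_sV_k=\p_sF_k+\p_j\big((\p_sg_k^{jl})\p_lV_k\big)\longrightarrow0\quad\text{in }X^{-1}.
\]
It follows that $\p_sV_k\to0$ in $X^1\subset W^{1,1}$.
\end{proof}

\section{Absence of necks -- proof of Theorem \ref{thm:neck}}\label{sec:neck}

Put $\bI=-I_\xi$, where $\xi=\xi_{A(x)}$. For a smooth map $v$ from a planar domain to $\N$ define
\[
f=\p_1v+\bI(v)\p_2v,\qquad \eta(v)=\|f\|_{L^2}+\sup_{y\in\R^2}\int\frac{|f(w)|}{|w-y|}\,dw .
\]
The quantity $\eta$ is invariant under translations and dilations, and
\begin{equation}\label{eq:en}
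|\nabla v|^2=2\,v^*\Omega_\xi(\p_1,\p_2)+|f|^2 .
\end{equation}

\begin{lem}\label{lem:osc}
Let $U'\subset U$ be either $D_r\subset D_{2r}$ or $\{2r<|w|<R/2\}\subset\{r<|w|<R\}$. If $E=\int_U|\nabla v|^2\le1$, then $\osc_{U'}v\le C(\sqrt E+\eta(v))$, with $C$ independent of $r$ and $R$.
\end{lem}

\begin{proof}
For discs, scale to $r=1$. From $\p_1v=-\bI\p_2v+f$ and $\p_2v=\bI\p_1v-\bI f$ we get
\[
\Delta v=-\{\bI(v),v\}_{12}+\operatorname{div}F,\qquad F=(f,-\bI f).
\]
The solution of $\Delta v'=-\{\bI(v),v\}_{12}$ with zero boundary values satisfies $|v'|\le CE$, by Wente's inequality \cite[Section 3.1]{Helein}. The Newtonian potential $v''$ of $\operatorname{div}(1_UF)$ satisfies $|v''|\le C\eta$. The remainder $v-v'-v''$ is harmonic. By Poincar\'e's inequality it is within $C(\sqrt E+\eta)$ of a constant in $L^2(U)$, which bounds its oscillation on $U'$.

For annuli, the disc case bounds the oscillation on each circle $|w|=t$ in $U'$. It remains to control the mean $\bar v(t)$ of $v$ on this circle. In polar coordinates $|\p_tv+t^{-1}\bI(v)\p_\theta v|=|f|$. Subtracting from $\bI(v)$ its mean on the circle, we see that $|\int\bI(v)\p_\theta v\,d\theta|\le C\int|\p_\theta v|^2d\theta$. Therefore
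\[
\int_r^R|\bar v'(t)|\,dt\le C\int_U|\nabla v|^2+C\int_U\frac{|f|}{|w|}\le C(E+\eta).\qedhere
\]
\end{proof}

Fix $\eps_1>0$ so small that $E,\eta\le\eps_1$ forces $v(U')$ into a small geodesic ball. On this ball $\Omega_\xi=d\beta$ with $|\beta|\le C$, and \eqref{eq:en} gives
\begin{equation}\label{eq:stokes}
\int\chi|\nabla v|^2=-2\int d\chi\wedge v^*\beta+\int\chi|f|^2\qquad\text{for }\chi\in C_c^\infty(U').
\end{equation}

Now consider planar maps $a_k$ with bounded energy and $\eta(a_k)\to0$. Along a subsequence the energy measures converge, and $a_k$ converges weakly to a weakly holomorphic map $a$. This map is continuous by Wente's inequality, hence holomorphic. Call an atom of mass at least $\eps_1$ of the limit measure a \textit{concentration point}. Near any other point we can pass to the limit in \eqref{eq:stokes}, because $a_k^*\beta\rightharpoonup a^*\beta$ in $L^2$. Comparing with \eqref{eq:stokes} for $a$ shows that the convergence is strong in $W^{1,2}_{\rm loc}$ there. By Lemma \ref{lem:osc} it is also locally uniform.

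The next proof is the usual bubble tree induction, as in \cite{PW}.

\begin{lem}\label{lem:tree}
Let $y$ be a concentration point. Along a subsequence there are non-constant $\bI$-holomorphic spheres $\phi_1,\dots,\phi_S$, $S\geq1$, obtained by rescaling $a_k$ near $y$, such that $\bigcup_s\phi_s(S^2)$ is connected and contains $a(y)$, and
\begin{equation}\label{eq:atom}
\lim_{\rho\to0}\lim_{k\to\infty}\int_{D_\rho(y)}a_k^*\alpha=\sum_s\int_{S^2}\phi_s^*\alpha\qquad\text{for all closed }\alpha .
\end{equation}
\end{lem}

\begin{proof}
Let $\mu$ be the mass of the atom. We argue by induction on $\lfloor2\mu/\eps_1\rfloor$. Choose $\rho$ so that $\overline D_{2\rho}(y)$ contains no other concentration point and $a$ has energy less than $\eps_1/4$ on it. Choose $s_k$ so that
\[
\max_{|y'-y|\le\rho}\int_{D_{s_k}(y')}|\nabla a_k|^2=\mu-\eps_1/2,
\]
and let $y_k$ attain the maximum. Then $s_k\to0$ and $y_k\to y$. A subsequence of $\hat a_k(w)=a_k(y_k+s_kw)$ converges weakly to a holomorphic map of finite energy. This map extends to a possibly constant sphere $\phi$. The concentration points of $\hat a_k$, if any, have mass at most $\mu-\eps_1/2$, so the inductive hypothesis applies to them.

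The energy of $a_k$ on $\{s_k<|w-y_k|<\rho\}$ is at most $3\eps_1/4+o(1)$. In particular $\hat a_k$ has no concentration point in $|w|>1$. For large $R$ let $N_{k,R}=\{Rs_k<|w-y_k|<1/R\}$. Apply \eqref{eq:stokes} with a cut-off that equals $1$ on $N_{k,R}$ and falls to zero across the two adjacent dyadic annuli. Since $\|d\chi\|_2\le C$,
\[
\limsup_{k\to\infty}\int_{N_{k,R}}|\nabla a_k|^2\le C\|\nabla\phi\|_{L^2(\{|w|>R/2\})}+C\|\nabla a\|_{L^2(D_{2/R}(y))}.
\]
The right side tends to zero as $R\to\infty$. By Lemma \ref{lem:osc}, so does $\limsup_k\osc_{N_{k,2R}}a_k$. Hence $\phi(\infty)=a(y)$.

Collect the spheres produced at the concentration points of $\hat a_k$, and add $\phi$ if it is non-constant. The energy estimate on $N_{k,R}$ gives \eqref{eq:atom}. Taking $\alpha=\Omega_\xi$ and using \eqref{eq:en} shows that the collection is non-empty. The spheres produced at a point $y'$ have connected union containing $\phi(y')$, and $a(y)\in\phi(S^2)$. So the whole union is connected and contains $a(y)$, whether or not $\phi$ is constant.
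\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:neck}}]
Part (i) is in Proposition \ref{prop:class}. Rotating both triples of structures by the same element of $SO(3)$ preserves \eqref{eq:tri}, so we may assume $\xi=(1,0,0)$. At $x$ we then have $i_1\p_1=\p_2$ and $i_2\p_1,\,i_3\p_1\in P$. Evaluating \eqref{eq:tri} on $\p_1$ gives, on $B_2$,
\[
|\p_1v_k+\bI(v_k)\p_2v_k|\le G_k:=C|\nabla_zV_k|+Cr_k|\nabla V_k| .
\]
By Proposition \ref{prop:mixed}, $G_k\to0$ in $W^{1,1}(\R^d)$. Along a subsequence, $G_k(\cdot,z)\to0$ in $W^{1,1}(\R^2)$ for a.e.\ $z$. The Sobolev and Hardy inequalities in the plane give
\[
\|G\|_{L^2}+\sup_y\int\frac{|G(w)|}{|w-y|}\,dw\le C\|\nabla G\|_{L^1}.
\]
We can therefore choose $z$ such that the maps $a_k=v_k(\cdot,z)$ are smooth on $D_1$, satisfy \eqref{eq:sliceclass}, and have $\eta(a_k)\to0$. By \eqref{eq:sliceclass} and \eqref{eq:en}, their energy on every $D_\rho$ tends to $2|\Omega(A)|>0$. They converge to $p$ away from $0$, and $0$ is a concentration point. Lemma \ref{lem:tree} now gives (ii) and (iii).
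\end{proof}

\section{Structure of blow-up sets -- proof of Theorem \ref{thm:structure}}\label{sec:structure}

By \eqref{eq:T}, each $T_\alpha$ is a cycle in $O$. It is an integral cycle if $[\alpha]$ is integral. For $v\in\R^3$ put $\omega_v=g(i_v\cdot,\cdot)$ and $\varphi_v=*\omega_v$. If $|v|=1$, then $\varphi_v$ has comass one and calibrates the $i_v$-complex $(d-2)$-planes. The oriented normal plane of $\Sigma$ at $x$ has the form $n\wedge i_{\xi_{A(x)}}n$, so
\begin{equation}\label{eq:angle}
\varphi_v(\vec\Sigma(x))=v\cdot\xi_{A(x)} .
\end{equation}

\textbf{Fact}: for each $v\in\R^3$ there is an integral class $\alpha_v$ such that $\alpha_v(A)$ and $v\cdot\xi_A$ have the same sign ($+$, $-$ or $0$) for all $A\in\A$.

Indeed, the real class $[\Omega_v]$ has these signs. The equalities among the conditions define a rational subspace of $H^2(\N,\R)$, and the inequalities define an open subset of it. This subset contains a rational class, and we clear denominators.

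\medskip

The next lemma is the main step. It says that the part of $\Sigma$ belonging to other complex structures cannot appear in arbitrarily small amounts.

\begin{lem}\label{lem:density}
For each compact $O'\subset O$ there are $c,r_1>0$ such that
\[
(\nu-\nu_\xi)(B_r(x))\ge c\,r^{d-2}\qquad\text{for all }\xi\in\Xi,\ x\in Z\cap O',\ r<r_1 .
\]
\end{lem}

\begin{proof}
No two elements of $\Xi$ are proportional. So there is $v\perp\xi$ that is orthogonal to no other element of $\Xi$. Let $T=T_{\alpha_v}$. Since $\A$ is finite, the measures $\|T\|$ and $\nu-\nu_\xi$ are comparable. By \eqref{eq:angle} and the choice of signs, $\varphi_v(\vec T)\ge c>0$ holds $\|T\|$-a.e. Also $x\in\spt T$, because $x\in Z$.

Work in normal coordinates at $x$, and let $\varphi^0$ be the constant form $\varphi_v(x)$. For small $r$ we have $\varphi^0(\vec T)\ge c/2$ in $B_r$. Put $\mathbf m(r)=\|T\|(B_r)>0$. For a.e.\ $r$, slicing and the isoperimetric inequality \cite[Sections 28 and 30]{Simon} give a compactly supported integral current $S$ with
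\[
\p S=\p(T\res B_r),\qquad \mathbf M(S)\le C\,\mathbf m'(r)^{\frac{d-2}{d-3}} .
\]
Since $\varphi^0$ is exact,
\[
\tfrac c2\,\mathbf m(r)\le(T\res B_r)(\varphi^0)=S(\varphi^0)\le C\,\mathbf m'(r)^{\frac{d-2}{d-3}} .
\]
Thus the derivative of the monotone function $\mathbf m^{1/(d-2)}$ is bounded below by a positive constant. Integrating proves the lemma.
\end{proof}

\textbf{Proof of (i).} We first check that the rectifiable varifold with weight $\nu$ has bounded mean curvature in $O$.\footnote{For hyperK\"ahler $\M$ it is stationary there, as also follows from \cite{LT}.} Let $X$ be a vector field with compact support in $O$ and flow $\Psi_t$. At a point with $\xi_{A(x)}=\xi$, the function $t\mapsto|d\Psi_t(\vec\Sigma)|-(\Psi_t^*\varphi_\xi)(\vec\Sigma)$ is non-negative and vanishes at $t=0$. Hence $\operatorname{div}_\Sigma X=(\mathcal L_X\varphi_\xi)(\vec\Sigma)$. Using $\Theta\,\xi=2\Omega(A)$, Cartan's formula and $\p T_{\Omega_a}=0$, we obtain
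\[
\int\operatorname{div}_\Sigma X\,d\nu=2\sum_aT_{\Omega_a}(\mathcal L_X\varphi_a)=2\sum_aT_{\Omega_a}(\iota_Xd\varphi_a).
\]
The last expression is at most $C\int|X|\,d\nu$ in modulus, as required.

The density of this varifold is bounded below, so its tangent varifolds are stationary rectifiable cones \cite[Section 42]{Simon}. By Almgren's stratification theorem (see \cite{White}), every point of its support outside a set of dimension at most $d-3$ has a tangent varifold that is a multiple of a plane.

Suppose that $x\in Z$ has such a tangent plane $P$, along radii $r_k\to0$. The sets of $i_\xi$-invariant $(d-2)$-planes in $T_x\M$, for $\xi\in\Xi$, are compact. They are pairwise disjoint, because a plane invariant under two of the structures is quaternionic, while $d-2$ is not divisible by $4$. So we can choose $\xi\in\Xi$ such that $P$ is not $i_{\xi'}$-invariant for any $\xi'\in\Xi\setminus\{\xi\}$. Near $x$, the tangent planes of $\nu-\nu_\xi$ then stay a definite distance from $P$. Varifold convergence gives $(\nu-\nu_\xi)(B_{r_k}(x))=o(r_k^{d-2})$, contradicting Lemma \ref{lem:density}. Hence $\dim Z\le d-3$.

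\medskip

\textbf{Proof of (ii).} The integral class $\alpha_e$ is positive on $\A$. In $O\setminus Z$ the sets $\Gamma_\xi$ are disjoint and relatively closed. So $T_{\alpha_e}\res\Gamma_\xi$ is an integral cycle there, with support $\Gamma_\xi$, and it is semicalibrated by $\varphi_\xi$. Spolaor \cite{Spolaor} proved that the interior singular set of a $k$-dimensional semicalibrated integral current has dimension at most $k-2$. For $k=2$ it is discrete, by De Lellis--Spadaro--Spolaor \cite{DSS}. The regular part is pseudoholomorphic, and is smooth by elliptic regularity. On it, the constancy theorem applied to all the $T_\alpha$ shows that $A$ is locally constant. So is $\Theta=2|\Omega(A)|$.

\medskip

\textbf{Proof of (iii).} By Theorem \ref{thm:neck} there are points $x_j\to x$ such that $u(x_j)$ lies on a non-constant $(-I_\xi)$-holomorphic sphere of uniformly bounded area. By Gromov compactness \cite{PW}, a subsequence of these spheres converges in Hausdorff distance to a non-empty finite union of non-constant holomorphic spheres. This union contains $u(x)=\lim u(x_j)$.

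\medskip

\textbf{Proof of (iv).} Given $\xi$ with $x\in\Gamma_\xi$, choose $v$ with $v\cdot\xi=1$ and $v\cdot\xi'=0$ for the other $\xi'$ with $x\in\Gamma_{\xi'}$. Near $x$ the integral cycle $T_{\alpha_v}$ has support $\Gamma_\xi$ and is semicalibrated by $\varphi_\xi$. \qed

\section{Prescribed singular sets -- proof of Theorem \ref{thm:example}}\label{sec:example}

We place a bubble of scale $\lambda(z)$ on each slice $z=\mathrm{const}$, with $\lambda$ vanishing to infinite order on $K$. We correct this map until it solves \eqref{eq:tri} to infinite order, and then absorb the remaining error into the structure of the domain.

\subsection{The approximate solution}

\textbf{Frames.} A frame $(e_0,\dots,e_3)$ on a $4$-manifold identifies each tangent space with $\mathbb H$. Left multiplication then defines an almost hyper-Hermitian structure with $e_a=i_ae_0$. The tensor $\mathcal F=du-\sum I_a\,du\,i_a$ satisfies $\mathcal Fi_a=I_a\mathcal F$. So \eqref{eq:tri} is equivalent to $\mathcal F(e_0)=0$, that is,
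\begin{equation}\label{eq:frame}
\sum_{a=0}^3L_a\,du(e_a)=0,\qquad L_0=\mathrm{Id},\quad L_a=-I_a\ \ (a=1,2,3).
\end{equation}
Put $\bI=L_1$ and $\bJ=L_2$, so that $L_3=\bJ\bI=-\bI\bJ$. The flat structure is given by the coordinate frame of $w=y_0+\sqrt{-1}\,y_1$, $z=y_2+\sqrt{-1}\,y_3$.

\textbf{The target.} After a rotation of the triple, $(\N,\bI)$ contains a smooth rational curve $\mathcal C$.\footnote{An integral class $D$ with $D^2=-2$ has type $(1,1)$ for $\pm I_\xi$ when $\Omega(D)\in\R\xi$. By Riemann--Roch one of $\pm D$ is effective. One of its components has negative square, and is a smooth rational curve by adjunction.} It has self-intersection $-2$, and a neighbourhood of it is biholomorphic to a neighbourhood of the zero section of $\mathcal O(-2)$; see \cite[Chapter III]{BHPV}. Thus there is a holomorphic submersion $\pi:\mathcal U\to\N$, defined on a neighbourhood $\mathcal U$ of $(\C^2\setminus0)\times\{0\}$ in $(\C^2\setminus0)\times\C$, whose fibres are the orbits of
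\[
S_t(U_1,U_2,U_3)=(U_1/t,\,U_2/t,\,t^2U_3),\qquad t\in\C^* .
\]
We parametrize $\mathcal C$ by $\iota(U_1/U_2)=\pi(U_1,U_2,0)$. Choose a smooth lift $\hat J:\mathcal U\to\mathrm{End}_\R(\C^3)$ with
\[
d\pi\circ\hat J=\bJ\circ d\pi,\qquad\hat J(S_tU)=S_t\hat J(U)S_t^{-1}\quad(t>0).
\]
To do so, choose it on $|U_1|^2+|U_2|^2=1$ and extend it by the second formula.

The form $\sigma(X,Y)=h(\bJ X,Y)+\sqrt{-1}\,h(\bI\bJ X,Y)$ is holomorphic symplectic, and $\sigma(X,\bJ X)=|X|^2$. Its ratio to the standard symplectic form of $\mathcal O(-2)$ is constant along $\mathcal C$. So on $\{U_3=0\}$ we have $\pi^*\sigma=c_0(U_2\,dU_1-U_1\,dU_2)\wedge dU_3$ with $c_0\ne0$. At such points $dU_3$ vanishes on $\ker d\pi$. Hence $X\mapsto(\hat JX)_3$ is complex antilinear there, and
\begin{equation}\label{eq:normal}
c_0\,(U_2X_1-U_1X_2)\,(\hat JX)_3=|d\pi(X)|^2\qquad\text{if }X_3=0 .
\end{equation}

\textbf{The domain.} Choose a lattice $\Lambda$ such that the closed disc of radius $3$ embeds in $\C/\Lambda$, and elliptic functions $\gamma(z)$ and $\kappa(w)$ as follows. The function $\gamma$ is a translate of $\wp$, with no pole or critical point in $|z|\le3$. The function $\kappa$ has exactly two poles, both simple. Only the pole $0$, of residue $1$, lies in $|w|\le3$, and $|w^2\kappa'(w)+1|\le\frac12$ on that disc. All this can be arranged by dilating a given lattice.

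Let $\tau>0$ be small and $0\le\eps\le\tau/4$. Flatten the regularized distance from $K$ \cite[Chapter VI]{Stein0} at the levels $\eps$ and $\tau$. This gives functions $\delta=\delta_\eps(z)$, comparable to $\min\{\dist(z,K)+\eps,\tau\}$ and smooth where positive, with
\[
|\nabla^j\delta|\le C_j\delta^{1-j},\qquad\delta=\tau\ \text{ for }|z|\ge2,\qquad\delta_\eps=\delta_0\ \text{ where }\dist(z,K)\ge C\eps .
\]
All constants and thresholds below are independent of $\eps$ and $\tau$. On $\{|w|\le2,\ |z|\le3,\ \delta>0\}$ set
\[
\lambda=e^{-1/\delta},\quad\rho=(|w|^2+\lambda^2)^{1/2},\quad U^0=\big(\gamma(z)w+\lambda w\kappa(w),\,w,\,0\big),\quad u^0=\pi(U^0)=\iota(\gamma+\lambda\kappa).
\]
The values of $S_\rho U^0$ lie in a fixed compact subset of $\mathcal U$. We have $U^0_2\p_wU^0_1-U^0_1\p_wU^0_2=\lambda w^2\kappa'$, and so
\begin{equation}\label{eq:u0}
C^{-1}\lambda\rho^{-2}\le|\nabla_wu^0|\le C\lambda\rho^{-2},\qquad|\nabla_zu^0|\le C+C\delta^{-2}\lambda\rho^{-1}.
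\end{equation}

\textbf{Weighted classes.} Write $f\in\Sc^{\theta,\mu}$ if $f$ is smooth on the part of the above domain where $\delta$ is below some threshold, and for all $j,l$ there is $C$ such that on this part
\[
|\nabla_z^j\nabla_w^lf|\le C\delta^{-C}\lambda^\theta\rho^{\mu-l}.
\]
Exponents add under products, and lowering either exponent enlarges the class. We have $\lambda^\theta\rho^\mu\in\Sc^{\theta,\mu}$. Since $\lambda\le\rho$, also $\Sc^{\theta,\mu}\subset\Sc^{\theta-t,\mu+t}$ for $t\ge0$. For $\C^3$-valued functions put
\[
\V^{\theta,\mu}=\{V:S_\rho V\in\Sc^{\theta,\mu}\}=\Sc^{\theta,\mu+1}\times\Sc^{\theta,\mu+1}\times\Sc^{\theta,\mu-2}.
\]
Then $U^0\in\V^{0,0}$, $\p_wU^0\in\V^{0,-1}$, $\p_{\bar z}U^0\in\V^{1,-1}$ and $\p_{\bar w}U^0=0$. Fix a smooth cut-off $0\le\chi\le1$, equal to $1$ on $[0,1]$ and supported in $[0,2)$. When no argument is shown, $\chi$ means $\chi(|w|)$.

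\subsection{Solving to infinite order}

Let $b(z)$ be a complex function and $D=\p_{\bar z}+b\,\p_w$. For the frame with $e_0+\sqrt{-1}\,e_1=2\p_{\bar w}$ and $e_2+\sqrt{-1}\,e_3=2D$, and for $u=\pi(U)$, the left side of \eqref{eq:frame} equals $2\,d\pi(\E(U))$, where
\[
\E(U)=\p_{\bar w}U+\hat J(U)\,DU .
\]
The function $b$ serves to cancel the one obstruction to solving $\E(U)=0$, which comes from $H^1(\mathcal C,\mathcal O(-2))\cong\C$.

\begin{lem}\label{lem:b}
There is $b=b(z)\in\Sc^{1,0}$ such that $\E(U^0)\in\V^{1,-1}$ and $\int\chi\,\E(U^0)_3\,dw=0$ for every $z$. Both $b$ and $\E(U^0)$ vanish where $\delta$ is locally constant.
\end{lem}

\begin{proof}
Here $dw$ is area measure. Put
\[
m_1=\int\chi\,(\hat J(U^0)\p_{\bar z}U^0)_3\,dw,\qquad m_2=\lambda\int\chi\,(\hat J(U^0)\p_wU^0)_3\,dw .
\]
By equivariance, $\hat J(U^0)$ preserves each class $\V^{\theta,\mu}$. Since $\int\rho^{-3}dw\le C/\lambda$, we get $m_1,m_2\in\Sc^{0,0}$. By \eqref{eq:normal},
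\[
c_0m_2=\int\chi\,\frac{|\p_{y_0}u^0|^2}{w^2\kappa'(w)}\,dw .
\]
The real part of $-1/(w^2\kappa')$ is at least $2/3$, so \eqref{eq:u0} gives $|m_2|\ge c>0$. Define $b$ by $\bar b=-\lambda m_1/m_2$. Antilinearity gives the vanishing of the integral, and $DU^0\in\V^{1,-1}$ gives the class of $\E(U^0)$. Where $\delta$ is locally constant, $\p_{\bar z}U^0=0$ and so $m_1=0$.
\end{proof}

Let $\mathcal Tf=\frac1{\pi w}*f$ be the Cauchy transform in $w$, and put
\[
G_\mu f=\mathcal Tf-\sum_{0\le l<\mu}\frac{w^l}{l!}\,(\p_w^l\mathcal Tf)(0,z),\qquad\text{so that }\p_{\bar w}G_\mu f=f .
\]

\begin{lem}\label{lem:G}
Let $\mu\in\{-\frac32,-\frac12,\frac12,\dots\}$, and let $f\in\Sc^{\theta,\mu-1}$ be supported in $\spt\chi$. If $\mu=-\frac32$, assume that $\int f\,dw=0$ for every $z$. Then $G_\mu f\in\Sc^{\theta,\mu}$.
\end{lem}

\begin{proof}
The operator commutes with $z$-derivatives. We may therefore fix $z$ and omit the factors $\delta^{-C}\lambda^\theta$. Use a dyadic partition of unity to write $f=\sum_sf_s$ over $s=\lambda,2\lambda,4\lambda,\dots$. Here $f_s$ is supported in $|w|\le2s$, and also in $|w|\ge s/2$ if $s>\lambda$. We have $|\nabla^jf_s|\le Cs^{\mu-1-j}$. Differentiating $f_s$ when $|w|\le4s$, and the kernel otherwise, gives
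\begin{equation}\label{eq:dyadic}
|\nabla^j\mathcal Tf_s(w)|\le Cs^{\mu+1}(s+|w|)^{-1-j}.
\end{equation}

Suppose first that $\mu>-1$. For $s<8\rho$ it follows that
\[
|\nabla^jG_\mu f_s|\le Cs^{\mu+1}\rho^{-1-j}+C\sum_{0\le l<\mu}s^{\mu-l}\rho^{l-j}.
\]
For $s\ge8\rho$, the function $\mathcal Tf_s$ is holomorphic on the disc of radius $s/2$, and $G_\mu f_s$ is its Taylor remainder. Thus $|\nabla^jG_\mu f_s|\le Cs^{\mu-n}\rho^{n-j}$, where $n$ is the least non-negative integer greater than $\mu$. Both bounds sum over $s$ to at most $C\rho^{\mu-j}$.

Now let $\mu=-\frac32$. For $|w|\le\lambda$ we sum \eqref{eq:dyadic} directly. For $|w|\ge\lambda$ we use $w\,\mathcal Tf=\mathcal T(wf)$, which holds because $\int f=0$, and apply the case $\mu=-\frac12$ to $wf$.
\end{proof}

\begin{prop}\label{prop:formal}
For small $\tau$ there is a smooth map $U:\{|w|\le2,\ |z|\le3,\ \delta>0\}\to\mathcal U$ such that, with estimates valid on this whole set,
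\[
U-U^0\in\V^{\frac12,\frac12}+\V^{\frac14,\frac32},\qquad\E(U)\in\V^{\frac14,\mu}\quad\text{for every }\mu .
\]
The map $U(\cdot,z)$ depends only on $z$ and the germ of $\delta$ at $z$, and $U=U^0$ where $\delta$ is locally constant.
\end{prop}

\begin{proof}
As $b\in\Sc^{0,1}$, the operator $D$ preserves each $\V^{\theta,\mu}$. Suppose that $U'-U^0\in\V^{\frac14,0}$ and $V\in\V^{\theta,\mu}$, with $\theta>0$ and $\mu\ge0$. For small $\delta$, both $S_\rho U'$ and $S_\rho(U'+V)$ are uniformly close to $S_\rho U^0$. The identity $S_\rho(\hat J(U')DU')=\hat J(S_\rho U')S_\rho DU'$ and the chain rule then give
\begin{equation}\label{eq:lin}
\E(U'+V)-\E(U')-\p_{\bar w}V\in\V^{\theta,\mu}.
\end{equation}

We construct $U^j=U^{j-1}+V^j$ with $V^j$ and $\E(U^j)$ in $\V^{\frac12,j-\frac12}$. To begin with, $\E(U^0)\in\V^{1,-1}\subset\V^{\frac12,-\frac12}$. Given $U^j$, put $f=\chi\E(U^j)$ and
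\[
V^{j+1}=-\big(G_{j+\frac32}f_1,\ G_{j+\frac32}f_2,\ G_{j-\frac32}f_3\big).
\]
Lemma \ref{lem:G} gives $V^{j+1}\in\V^{\frac12,j+\frac12}$. Its integral condition is needed only for $f_3$ when $j=0$, and Lemma \ref{lem:b} provides it. By \eqref{eq:lin},
\[
\E(U^{j+1})\in(1-\chi)\E(U^j)+\V^{\frac12,j+\frac12}.
\]
The first term is supported where $\rho\ge1$, so it lies in $\V^{\frac12,j+\frac12}$ too. This completes the induction. The threshold for $\delta$ may shrink at each step.

We now sum by Borel's method. Put $\tilde V^j=\chi(\delta/t_j)V^j$, with $t_j\downarrow0$ to be chosen. The derivatives of $\chi(\delta/t)$ are bounded by $C\delta^{-C}$ uniformly in $t$, and $\delta^{-C}\lambda^{1/4}\to0$ as $\delta\to0$. So we can take $t_j$ so small that $\tilde V^j$ is defined everywhere and
\[
|\nabla_z^i\nabla_w^l(S_\rho\tilde V^j)|\le6^{-j}\lambda^{\frac14}\rho^{j-\frac12-l}\qquad\text{for }i+l\le j .
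\]
Let $U=U^0+\sum_{j\ge1}\tilde V^j$, a locally finite sum. Since $\rho\le3$, we have $\sum_{i>j}\tilde V^i\in\V^{\frac14,j+\frac12}$ for each $j$. The case $j=1$ gives the assertion on $U-U^0$. It also shows that, for small $\tau$, $S_\rho U$ stays in a compact subset of $\mathcal U$.

On $\{\delta<t_j\}$ the tail equals $U-U^j$, so \eqref{eq:lin} gives $\E(U)\in\V^{\frac14,j-\frac12}$ there. On $\{\delta\ge t_j\}$ all the weights are bounded below and all derivatives of $U$ are bounded, so the same estimates hold with larger constants. The last two assertions hold at each step of the construction.
\end{proof}

\subsection{Correcting the structure}

\textbf{The map.} Let $\lambda_*=e^{-1/\tau}$ and $u_*=\iota(\gamma(z)+\lambda_*\kappa(w))$. This is a meromorphic map on $\M=(\C/\Lambda)^2$. It is discontinuous exactly at the two points $x_1,x_2$ where both $\gamma$ and $\kappa$ have poles. Resolving the indeterminacy shows that it has finite energy and satisfies \eqref{eq:closed}. Let $U_*$ be $U^0$ with $\lambda_*$ in place of $\lambda$. Where $\delta=0$, put $b=0$ and $U=(\gamma w,w,0)$. Define
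\[
u_\eps=\pi\big(\chi U+(1-\chi)U_*\big)\ \text{ on }\mathcal B=\{|w|\le2,\ |z|\le3\},\qquad u_\eps=u_*\ \text{ elsewhere}.
\]
The definitions match, since $U=U_*$ for $|z|>2$. For $\eps>0$ the map $u_\eps$ is smooth off $\{x_1,x_2\}$.

We take $u=u_0$. It is smooth off $(\{0\}\times K)\cup\{x_1,x_2\}$, because for $w\ne0$ the difference $U-(\gamma w,w,0)$ vanishes to infinite order on $\{\delta=0\}$. Let $z_0\in K$. Then $u(w,z_0)=\iota(\gamma(z_0))$ for small $w\ne0$. On the other hand $u(0,z)\to\iota(\infty)$ as $z\to z_0$ in the dense complement of $K$. So $\Sing_u$ is exactly the set claimed.

\textbf{A lower bound for the differential.} On $|w|\le1$, Proposition \ref{prop:formal} gives
\begin{equation}\label{eq:diff}
u_\eps-u^0\in\Sc^{0,1}\cap\Sc^{\frac14,\frac12}.
\end{equation}
We claim that $|du_\eps|\ge c>0$ at all smooth points of $\mathcal B$, if $\tau$ is small. Where $|w|\le\lambda^{2/3}$, we have $|\nabla_wu^0|\ge c\lambda^{-1/3}$ by \eqref{eq:u0}, while $|\nabla_w(u_\eps-u^0)|\le C\delta^{-C}$. Where $\lambda^{2/3}\le|w|\le1$, the quantities $\lambda\kappa$, $\nabla_z(\lambda\kappa)$ and $\nabla_z(u_\eps-u^0)$ tend uniformly to zero with $\tau$, and $\gamma'\ne0$. Finally, on $\frac12\le|w|\le2$ we have $u_\eps\to\iota\circ\gamma$ in $C^\infty$ as $\tau\to0$. This proves the claim.

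\textbf{The frame.} Define a smooth frame $\tilde e$ by $\tilde e_0+\sqrt{-1}\,\tilde e_1=2\p_{\bar w}$ and $\tilde e_2+\sqrt{-1}\,\tilde e_3=2(\p_{\bar z}+\chi b\,\p_w)$. The error
\[
F=\sum_{a=0}^3L_a\,du_\eps(\tilde e_a)
\]
vanishes outside a compact subset of the interior of $\mathcal B$. Since $\dim\N=4$, the vectors $L_0X,\dots,L_3X$ form an orthonormal basis whenever $X$ is a unit vector. Taking transposes with respect to the flat metric and $h$, we deduce that
\[
\sum_{a=0}^3L_a\,du_\eps\,(du_\eps)^TL_a^T=|du_\eps|^2\,\mathrm{Id}.
\]
Therefore $u_\eps$ solves \eqref{eq:frame} exactly for the vector fields
\[
e_a=\tilde e_a-Y_a,\qquad Y_a=|du_\eps|^{-2}(du_\eps)^TL_a^TF\ \text{ on }\mathcal B,\qquad Y_a=0\ \text{ elsewhere}.
\]

We check that the $Y_a$ are smooth and small. On $\{|w|\le1,\ \delta>0\}$ we have $u_\eps\in\Sc^{0,0}$ and $|du_\eps|\geq c$. So each derivative of $|du_\eps|^{-2}(du_\eps)^TL_a^T$ is bounded by $C\delta^{-C}\rho^{-C}$. Also $F=2\,d\pi_{S_\rho U}(S_\rho\E(U))$ lies in $\Sc^{\frac14,\mu}$ for every $\mu$. Hence
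\begin{equation}\label{eq:Y}
|\nabla^jY_a|\le C_j\lambda^{1/5}\qquad\text{for all }j .
\end{equation}
Thus $Y_a$ extends smoothly by zero across $\{|w|\le1,\ \delta=0\}$, and in particular across $\{0\}\times K$. On $\frac12\le|w|\le2$ it is smooth and tends to zero in $C^\infty$ as $\tau\to0$. For small $\tau$, then, $(e_a)$ is a smooth frame, as close as we wish to the flat one. We fix such a $\tau$.

\textbf{The limit $\eps\to0$.} The maps and frames for $\eps$ and for $0$ coincide where $\dist(z,K)>C\eps$. On the remaining set $\delta_0,\delta_\eps\le C\eps$, so by Proposition \ref{prop:formal} and \eqref{eq:Y} the frames differ by $O(e^{-c/\eps})$ in every $C^j$. The structures therefore converge smoothly. By \eqref{eq:u0} and \eqref{eq:diff},
\[
\int_{|w|\le2}|du_\eps|^2(w,z)\,dw\le C\qquad\text{for all }|z|\le3\text{ and }\eps\ge0 .
\]
Since $u_\eps\to u$ a.e., we conclude that $u\in W^{1,2}$ and $u_\eps\rightharpoonup u$. For $\eps>0$ the map $u_\eps$ satisfies \eqref{eq:closed}, because it equals $u_*$ near its two singular points.

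If $K$ has zero area, then
\[
\int|du_\eps-du|^2\le C\,\big|\{z:\dist(z,K)\le C\eps\}\big|\longrightarrow0 .
\]
So \eqref{eq:closed} passes to the limit, which proves (i).

In general, the same bound shows that only the slices with $z\in K$ contribute to the defect measure. On such a slice $\lambda\to0$, and $\zeta\mapsto u^0(\lambda\zeta,z)$ converges locally smoothly to the parametrization $\iota(\gamma(z)+1/\zeta)$ of $\mathcal C$. By \eqref{eq:u0}, $|\nabla_wu^0|^2dw$ converges to a point mass of weight $2\,\mathrm{Area}(\mathcal C)$ at $w=0$. By \eqref{eq:u0} and \eqref{eq:diff}, the remaining part of $du_\eps$ converges to $du$ in $L^2$ on the slice. Dominated convergence in $z$ shows that the defect measure is $2\,\mathrm{Area}(\mathcal C)\,\Hc^2\res(\{0\}\times K)$. This proves (ii). \qed

\section{An application to Fueter maps}\label{sec:Fueter}

Let $Y$ be a closed $3$-manifold with an orthonormal frame $(e_1,e_2,e_3)$, and let $H_\ell\to H$ in $C^\infty(Y\times\N)$. Consider smooth maps $f_\ell:Y\to\N$ of bounded energy that solve
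\[
\sum_aI_a\,df_\ell(e_a)=\nabla H_\ell(f_\ell),
\]
where the gradient is taken along $\N$. Walpuski's compactness theory \cite{Wal}, stated in \cite{Rz} for varying $H_\ell$, gives the analogues of (F1) and (F2). Let $f$ be the limit, $\nu$ the defect measure and $\Gamma=\spt\nu$. Walpuski conjectured that $\Gamma$ is an embedded balanced graph with constant density along its edges. We obtain this where $f$ is smooth. Write $e_\xi=\sum\xi_ae_a$.

\begin{thm}
Along a subsequence the following hold.
\begin{description}
\item[(i)] For $\nu$-a.e.\ $y$ the line $T_y\Gamma$ is spanned by a unit vector $e_\xi$, and $\Theta(y)$ is the total energy of finitely many $(-I_\xi)$-holomorphic bubbles with connected union. If $f$ is smooth near $y$, this union contains $f(y)$.
\item[(ii)] In the open set where $f$ is smooth, $\Gamma$ is a locally finite embedded graph. Each edge carries a constant class $A$, is an integral curve of $e_{\xi_A}$, and has density $2|\Omega(A)|$. At each vertex the incoming and outgoing classes have the same sum.
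\end{description}
\end{thm}

In particular, hypothesis (ii) of \cite[Theorem 1.1]{Rz} holds whenever $f$ is smooth and $\nu\ne0$. By that theorem, bubbling with a smooth limit occurs only for $H$ in a set of infinite codimension.

\begin{proof}
On $\M=S^1\times Y$ use the frame $(\p_t,e_1,e_2,e_3)$, and put $u_\ell(t,y)=f_\ell(y)$. These maps satisfy \eqref{eq:closed}. They satisfy \eqref{eq:tri} with an added term $\mathfrak p_\ell(y,u_\ell)$, where $\mathfrak p_\ell$ is bounded in $C^1$. Beyond (F1) and (F2), Sections \ref{sec:blowup}--\ref{sec:structure} use the equation in three places.
\begin{itemize}
\item Identity \eqref{eq:pull} acquires an error bounded in $L^2$. Its limit does not charge $\Sigma$, so \eqref{eq:q} is unchanged.
\item In Proposition \ref{prop:mixed}, $R_k$ acquires a term $O(r_k(1+|\nabla v_k|))$, which tends to zero in $L^2$.
\item In the proof of Theorem \ref{thm:neck}, $\p_1v_k+\bI\p_2v_k$ acquires a term $O(r_k)$, so that still $\eta(a_k)\to0$.
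\end{itemize}
Theorems \ref{thm:neck} and \ref{thm:structure} thus hold, and the sets and measures in them are invariant under $S^1$. This gives (i).

For (ii) we regard $Z$ and $\nu_\xi$ as objects on $Y$. Suppose that $y_k\in Z$ converge to $y\in Z$, with $y_k\ne y$. Rescale around $y$ by $r_k=\dist(y_k,y)$. A subsequence of the rescaled varifolds converges to a finite union of rays. Near the limit of the rescaled points $y_k$, this union is contained in a line. As in Section \ref{sec:structure}, it follows that $(\nu-\nu_\xi)(B_{\theta r_k}(y_k))=o(r_k)$ for some $\xi$ and some $\theta>0$. This contradicts Lemma \ref{lem:density}, so $Z$ is discrete.

The singular set in Theorem \ref{thm:structure}(ii) is discrete and $S^1$-invariant, hence empty. So $\Gamma\setminus Z$ is a relatively closed smooth curve, and each component is an integral curve of one of the finitely many fields $e_\xi$. Let $y\in Z$ and let $r$ be small. Every component of $\Gamma\cap B_r(y)\setminus\{y\}$ that meets $B_{r/2}(y)$ reaches $\p B_r(y)$, so it has length at least $r/2$. As $\Gamma$ has finite length, there are finitely many such components. The condition at the vertices is $\p T_\alpha=0$.
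\end{proof}

\end{document}
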